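\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\bfe}{\mathbf e}
\newcommand{\Ch}{\operatorname{Ch}}
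\newcommand{\rk}{\operatorname{rk}}
\newcommand{\re}{\operatorname{Re}}

\title{Pfister divisors and Hoffmann's conjecture for~$I^4$ and~$I^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let~$q$ be an anisotropic quadratic form of dimension~$2^n+2^{n-1}$ in the~$n$th power of the fundamental ideal of a field of characteristic different from two. A conjecture going back to Hoffmann predicts that~$q$ is the product of an~$(n-2)$-fold Pfister form and an Albert form. This is known for~$n\le 3$ and, after a field extension of odd degree, for~$n=4$. We prove two results over the base field itself. First, for every~$n\ge4$ the form~$q$ is divisible by a~$2$-fold Pfister form; in particular it splits over a quadratic extension. Second, the conjecture holds for~$n\le5$, which classifies the anisotropic forms of dimension~$24$ in~$I^4$ and of dimension~$48$ in~$I^5$.

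MSC2020 [11E04] [11E39] [11E81] [14C25]
\end{abstract}

\section{Introduction}

The Witt ring of a field~$F$ of characteristic different from two is filtered by the powers~$I^n(F)$ of its fundamental ideal. The solution of Milnor's conjecture describes the quotients of this filtration, but says little about the shape of an individual form in~$I^n(F)$. One expects a precise description when the dimension of the form is small.

By the Arason--Pfister Hauptsatz, the smallest dimension of a non-zero anisotropic form in~$I^n(F)$ is~$2^n$, and the forms of this dimension are similar to Pfister forms. By work of Pfister~\cite{Pf}, Hoffmann~\cite{Ho}, Vishik and Karpenko~\cite{Ka}, the next dimension which can occur is~$2^n+2^{n-1}$. For~$n=2$ one finds here the \emph{Albert forms}, that is, the six-dimensional forms of trivial discriminant. The expected answer in general is the following:
\begin{quote}
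Every anisotropic form of dimension~$2^n+2^{n-1}$ in~$I^n(F)$ is the tensor product of an~$(n-2)$-fold Pfister form and an Albert form.
\end{quote}
Pfister~\cite[Satz~14]{Pf} proved this for~$n=3$ in 1966, and Hoffmann~\cite[Conjecture~2]{Ho} conjectured it for~$n=4$. We refer to the general statement, for which see~\cite[Conjecture~1.8]{Lo} and~\cite[Conjecture~6.4]{HOR}, as Hoffmann's conjecture.

The closest earlier work is that of Harvey--Karpenko~\cite{HK}. They showed that, for~$n\ge3$, such a form splits over an extension of degree not divisible by four, and deduced the case~$n=4$ after a field extension of odd degree. Lorenz~\cite{Lo} proved the conjecture over rigid fields and over iterated Laurent series extensions of linked fields. Scully~\cite{Sc} proved its analogue for symmetric bilinear forms in characteristic two, by methods special to that characteristic.

In this paper we show that Pfister divisors of small fold descend along extensions of odd degree, and we use this to settle the cases~$n=4$ and~$n=5$. For~$n\ge6$ we find two of the~$n-2$ predicted binary factors; we do not prove the full conjecture there.

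\medskip

Our first result holds for all~$n\ge4$, and contains the case~$n=4$ of the conjecture.

\begin{theorem*}[Theorem~\ref{thmDivisor}]
For~$n\ge4$, every anisotropic form of dimension~$2^n+2^{n-1}$ in~$I^n(F)$ is divisible by a~$2$-fold Pfister form over~$F$.
\end{theorem*}

We find the two slots of the Pfister form one after the other. The main step is Theorem~\ref{thmDescent}, which says that a slot defined over an extension of odd degree can be replaced by one defined over~$F$. As in Springer's theorem, we interpolate by polynomials and pass to a residual point of smaller odd degree. However, a slot is defined by several equations rather than one. We interpolate in such a way that all but one of the resulting polynomials have too small a degree to vanish at the given point without being zero.

To begin the descent we need slots in odd degree. For the first slot this is the theorem of Harvey--Karpenko. For the second we strengthen their result, by showing in Section~\ref{secCurve} that the form splits over the function field of a curve with odd Euler characteristic.

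\medskip

For~$n=5$ a third slot is needed. It comes from the following subform theorem, which applies to forms of any dimension.

\begin{theorem*}[Theorem~\ref{thmSubform}]
Let~$\pi$ be a~$2$-fold Pfister form dividing a~$3$-fold Pfister form~$\tau$. If an anisotropic multiple of~$\pi$ becomes isotropic over~$F(\tau)$, then it has a subform similar to~$\tau$.
\end{theorem*}

Together, the two theorems give the classification.

\begin{theorem*}[Theorem~\ref{thmMain}]
Hoffmann's conjecture holds for~$n=4$ and~$n=5$, over every field of characteristic different from two.
\end{theorem*}

\section{Notation}

All fields have characteristic different from two, and all quadratic forms are non-degenerate. We write~$i_W(\gamma)$ for the Witt index of a form~$\gamma$ and~$F(\gamma)$ for the function field of its projective quadric. We put~$\pf a=\qf{1,-a}$ and~$\pf{a_1,\dots,a_k}=\pf{a_1}\otimes\dots\otimes\pf{a_k}$. We use freely Witt cancellation, the Cassels--Pfister subform theorem, and Springer's theorem that anisotropic forms stay anisotropic over extensions of odd degree. For these and the following facts, see~\cite{La,EKM}.

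Let~$\pi$ be an anisotropic Pfister form of dimension at least two. An anisotropic form~$\gamma$ is divisible by~$\pi$ if and only if its class lies in~$\pi W(F)$, if and only if~$\gamma_{F(\pi)}$ is hyperbolic. Here~$F(\pi)$ may be replaced by the function field of any neighbour of~$\pi$. If these conditions hold and~$y$ is a non-zero value of~$\gamma$, then~$\gamma\cong y\pi\perp\gamma'$ with~$\gamma'$ divisible by~$\pi$.

Let~$O$ be a discrete valuation ring containing~$F$, and suppose that~$\gamma$ is anisotropic over its residue field. Then~$\gamma$ takes unit values on primitive vectors over~$O$. Thus the non-zero values of~$\gamma$ over the fraction field have even valuation, and a vector~$v$ is integral as soon as~$\gamma(v)$ is integral. An anisotropic form stays anisotropic over the function field of a smooth variety with a rational point.

Throughout, we fix~$n\ge4$, put~$r=2^{n-2}$, and let~$q$ be an anisotropic form in~$I^n(F)$ of dimension~$6r=2^n+2^{n-1}$. We will need the gap theorem in the following form.

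\begin{theorem}[Arason--Pfister, Vishik, Karpenko; see~\cite{Ka}]\label{thmGap}
A non-zero anisotropic form in~$I^n$ of dimension less than~$6r$ is similar to an~$n$-fold Pfister form.
\end{theorem}

Thus~$i_W(q_E)\in\{0,r,3r\}$ for every extension~$E|F$. Since~$q$ is not similar to a Pfister form, its Witt index over~$F(q)$ is~$r$.

\section{Slots and hermitian bundles}\label{secSlots}

In this section we express divisibility by a Pfister form of fold one or two in terms of hermitian forms, in a way which treats both cases at once.

Let~$K$ be either~$F$ or a quadratic field extension~$F(\sqrt s)$. We write~$\alpha\mapsto\bar\alpha$ for the identity in the first case and the non-trivial automorphism in the second, and put~$\re\alpha=(\alpha+\bar\alpha)/2$. Let~$\pi_K$ be the form~$\alpha\mapsto\alpha\bar\alpha$, which is~$\qf1$ or~$\pf s$. A multiple~$\gamma$ of~$\pi_K$ can be written as~$\gamma(v)=h(v,v)$, for a hermitian form~$h$ on a right~$K$-vector space~$V$.

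For a field~$E|F$ and~$a\in E^\times$, we put~$E_a=E(\sqrt a)$ if~$K=F$. If~$K\ne F$, we let~$E_a$ be the function field over~$E$ of the conic~$x^2-sy^2=a$.

\begin{definition}
We call~$a$ a \emph{slot} of~$\gamma$ over~$E$, relative to~$K$, if~$\gamma$ is hyperbolic over~$E_a$.
\end{definition}

When~$\gamma_E$ is anisotropic, this means that~$\gamma_E$ is divisible by~$\pi_K\otimes\pf a$.

Put~$K_E=K\otimes_FE$, and define an~$E$-algebra with involution~$*$ by
\[
B_E(a)=K_E\oplus K_Ej,\qquad j^2=a,\quad j\alpha=\bar\alpha j,\qquad (\alpha+\alpha'j)^*=\bar\alpha+\alpha'j.
\]
The form~$h$ extends to a non-degenerate hermitian form~$h_a$ on the right module
\[
V_E(a)=V\otimes_KB_E(a)=V_E\oplus V_Ej,
\]
and for~$v,w\in V_E$ we have
\begin{equation}\label{eqValue}
h_a(v+wj,v+wj)=\gamma(v)+a\gamma(w)+2h(v,w)j.
\end{equation}

\begin{lemma}\label{lemSlots}
\begin{enumerate}
\item If~$B_E(a)$ is a division algebra, then the maximal totally isotropic submodules of~$V_E(a)$ have dimension~$2i_W(\gamma_{E_a})$ over~$E$. In particular,~$h_a$ is hyperbolic if and only if~$a$ is a slot.
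\item Suppose that~$\gamma_E$ is anisotropic. If~$h_a$ or~$\gamma_{E_a}$ is isotropic, then~$B_E(a)$ is a division algebra.
\item Suppose that~$\gamma_E$ is anisotropic and that~$a$ is a slot. For each non-zero~$v_0\in V$ there is~$v\in V_E$ with~$h(v,v_0)=0$ and~$\gamma(v)=-a\gamma(v_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If~$K=F$ then~$h_a$ is the bilinear form of~$\gamma_{E_a}$. Otherwise~$B_E(a)$ is the quaternion algebra~$(s,a)_E$, and~$*$ is an orthogonal involution of discriminant~$s$. Over~$E_a$ this involution is adjoint to~$\pf s$. Diagonalizing~$h$, we see that~$h_a$ is Morita equivalent over~$E_a$ to a form similar to~$\gamma$. Now an anisotropic hermitian form over a quaternion division algebra with orthogonal involution stays anisotropic over the function field of the associated conic, by Parimala--Sridharan--Suresh~\cite{PSS} (see also~\cite{De}). This gives~(i).

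(ii) If~$B_E(a)$ is not a division algebra, then~$E_a$ is equal to~$E$ or purely transcendental over it, so~$\gamma_{E_a}$ is anisotropic. If~$v+wj$ is a non-zero isotropic vector, then~\eqref{eqValue} shows that~$v$ and~$w$ span over~$K_E$ a subform of~$\gamma_E$ similar to~$\pi_K\otimes\pf a$. This is the norm form of~$B_E(a)$, which is therefore anisotropic.

(iii) By~(i) and~(ii) there is a Lagrangian submodule of~$V_E(a)$. It meets~$V_E$ trivially, so it contains a vector of the form~$v+v_0j$. Now apply~\eqref{eqValue}.
\end{proof}

Next we let~$a$ vary. Let~$C$ be a smooth connected curve over~$F$, or the spectrum of its local ring at a closed point. Let~$\cM$ be a line bundle on~$C$ and~$f$ a non-zero section of~$\cM^{2}$. The same formulae, with~$j^2=f$, define a sheaf of algebras and a hermitian module
\[
\cB=(K\otimes\cO_C)\oplus(K\otimes\cM^{-1})j,\qquad \cV=V\otimes_K\cB,\qquad h_f:\cV\times\cV\to\cB.
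\]
We trivialize~$\cM$ at a point whenever convenient; a change of trivialization multiplies~$f$ by a square. Let~$N$ be a totally isotropic submodule of the generic fibre of~$\cV$. We write~$\cN$ and~$\cN^\perp$ for the saturated subsheaves of~$\cV$ with generic fibres~$N$ and~$N^\perp$, and put
\[
\cE=\cN^\perp/\cN.
\]
This is a vector bundle and a~$\cB$-module, and it inherits the form~$h_f$. Sublagrangian reductions of this kind are used by Merkurjev--Tignol~\cite{MT} to prove the excellence of function fields of conics.

\begin{lemma}\label{lemBundle}
The fibre of~$\cE$ at a point~$z$ is~$\cN(z)^\perp/\cN(z)$, and~$\cE\cong\cE^\vee\otimes\cM^{-1}$. In particular, if~$C=\PP^1$ and~$\cM=\cO(d)$, then~$\deg\cE=-\frac d2\rk\cE$.
\end{lemma}

\begin{proof}
Define~$\ell:\cB\to\cM^{-1}$ by~$\ell(\alpha+\alpha'j)=\re\alpha'$. Then
\[
\ell\bigl(h_f(v+wj,v'+w'j)\bigr)=\re h(v,w')+\re h(v',w)
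\]
is a perfect symmetric pairing on~$\cV$, even at the zeros of~$f$. The pairing~$(x,y)\mapsto\ell(xy)$ on~$\cB$ is also perfect. Hence a submodule of any fibre has the same orthogonal for~$h_f$ as for~$\ell\circ h_f$. The assertions now follow from the corresponding ones for the perfect pairing~$\ell\circ h_f$.
\end{proof}

\begin{corollary}\label{corFibres}
Suppose that~$\gamma=q$ and that the generic fibre of~$h_f$ is isotropic. Then~$N$ can be chosen of dimension~$2r$ over~$F(C)$, so that~$\rk\cE=8r$. For such a choice, let~$z$ be a point of~$C$ with values in a field~$E$, with~$f(z)\ne0$.
\begin{enumerate}
\item If~$\cB(z)$ is a division algebra and~$f(z)$ is a slot over~$E$, then~$\cE(z)$ is hyperbolic.
\item If~$q_E$ is anisotropic and~$\cE(z)$ is isotropic, then~$f(z)$ is a slot over~$E$.
\end{enumerate}
\end{corollary}

\begin{proof}
The existence of~$N$ follows from Lemma~\ref{lemSlots} and Theorem~\ref{thmGap}. In~(i), the form~$\cE(z)$ is Witt equivalent to the hyperbolic form~$h_{f(z)}$. In~(ii), the fibre~$\cV(z)$ has a totally isotropic submodule of dimension greater than~$2r$. By Lemma~\ref{lemSlots}, the Witt index of~$q$ over~$E_{f(z)}$ exceeds~$r$, and so it is~$3r$.
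\end{proof}

\section{Odd degree descent}

In this section~$F$ has characteristic zero. We keep the notation of Section~\ref{secSlots}, with~$\gamma=q$; in particular,~$q$ is assumed to be divisible by~$\pi_K$.

\begin{theorem}\label{thmDescent}
If~$q$ has a slot relative to~$K$ over an extension~$L|F$ of odd degree, then it has a slot relative to~$K$ over~$F$.
\end{theorem}

\begin{proof}
Let~$a\in L^\times$ be a slot and suppose that~$m=[L:F]>1$. By induction, it suffices to find a slot over an extension of odd degree less than~$m$. We identify~$L$ with the residue field of a closed point~$P$ of the affine line with coordinate~$u$, and put~$d=m-1$.

\textbf{Step 1:} We interpolate the slot. Fix a non-zero~$v_0\in V$, with orthogonal complement~$V_0$ for~$h$. By Lemma~\ref{lemSlots}(iii) there is~$v\in V_0\otimes_FL$ with~$q(v)=-aq(v_0)$. Lift it to a polynomial~$w\in V_0\otimes_FF[u]$ of degree at most~$d$, and put
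\[
f=-q(w)/q(v_0)\in H^0(\PP^1,\cO(2d)).
\]
Then~$f(P)=a$, and~$w+v_0j$ is isotropic for~$h_f$ by~\eqref{eqValue}. Taking~$\cM=\cO(d)$ in Corollary~\ref{corFibres}, we get a submodule~$N$ and a bundle~$\cE$ on~$\PP^1$ of rank~$8r$ and degree~$-4rd$.

\textbf{Step 2:} We find a vector whose length is a scalar. The fibre~$\cE(P)$ is hyperbolic, by Lemma~\ref{lemSlots}(ii) and Corollary~\ref{corFibres}(i). Choose a Lagrangian submodule in it, and let~$\cE'\subset\cE$ be the sheaf of sections whose value at~$P$ lies in this submodule. Then~$\deg\cE'=-4rd-4rm$, so that
\[
\chi(\cE'(d))=-4rd-4rm+8r(d+1)=4r>0.
\]
Let~$x$ be a non-zero global section of~$\cE'(d)$. Since~$h_f(x,x)$ is a symmetric section of~$\cB(2d)$, we can write
\[
h_f(x,x)=g+g'j,\qquad g\in H^0(\cO(2d)),\quad g'\in K\otimes H^0(\cO(d)).
\]
Both~$g$ and~$g'$ vanish at~$P$. But~$P$ has degree~$m>d$, so~$g'=0$.

If~$g\ne0$, then~$\operatorname{div}(g)-P$ is an effective divisor of odd degree~$m-2$. Hence there is a closed point~$z$ of odd degree at most~$m-2$ at which~$g$ has odd order. If~$g=0$, we let~$z$ be any rational point.

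\textbf{Step 3:} We specialize at~$z$. The form~$q$ is anisotropic over~$F(z)$, so~$f=-q(w)/q(v_0)$ has even order at~$z$. After multiplying~$j$ by a power of a uniformizer, we may assume that~$f$ is a unit at~$z$. We repeat the construction of~$\cE$ over the local ring at~$z$, with this~$f$ and the same~$N$. Rescale~$x\in N^\perp/N$ to be a primitive vector of the resulting lattice. Then~$h_f(x,x)$ is an element of the local ring which is either zero or of odd valuation. It therefore vanishes at~$z$, and~$x(z)$ is a non-zero isotropic vector. By Corollary~\ref{corFibres}(ii), the element~$f(z)$ is a slot over~$F(z)$.
\end{proof}

\section{A splitting curve}\label{secCurve}

We continue to assume that~$F$ has characteristic zero. The purpose of this section is to prove the following.

\begin{proposition}\label{propCurve}
There is a smooth connected projective curve~$Z$ over~$F$, with~$\chi(Z,\cO_Z)$ odd, such that~$q$ is hyperbolic over every field over which~$Z$ has a point.
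\end{proposition}

As in~\cite{HK}, we work on the maximal orthogonal Grassmannian and start from Vishik's~$J$-invariant. The additional ingredient is a Landweber--Novikov operation.

\subsection{Chow groups}

Since~$q$ has trivial discriminant, the variety of its totally isotropic subspaces of dimension~$3r$ has two components, both defined over~$F$. Let~$Y$ be one of them. All its closed points have even degree. We write~$\bar Y$ for its base change to an algebraic closure, and~$Q$ for the quadric of~$q$ over that field. Let~$\Lambda$ be the tautological bundle on~$\bar Y$. The bundle of lines in~$\Lambda$ has smooth projections
\[
\rho:\PP(\Lambda)\to\bar Y,\qquad \PP(\Lambda)\to Q.
\]
For~$1\le i<3r$, let~$Z_i\subset\PP(\Lambda)$ be the inverse image of a linear subspace of~$Q$ of dimension~$3r-1-i$. Writing~$\Ch$ for Chow groups modulo~$2$, we put~$e_i=\rho_*[Z_i]\in\Ch^i(\bar Y)$, and~$e_i=0$ for~$i\ge3r$. We use the following facts from~\cite{Vi} and~\cite[\S\S86--88]{EKM}.
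\begin{itemize}
\item The ring~$\Ch(\bar Y)$ is generated by the~$e_i$, with defining relations~$e_i^2=e_{2i}$. The product~$e_1\cdots e_{3r-1}$ is the class of a point.
\item The Chern classes~$c_k(\Lambda)$, for~$k\ge1$, vanish in~$\Ch(\bar Y)$.
\item The class~$e_i$ comes from~$\Ch(Y)$ unless~$3r-1-i$ is the Witt index of~$q$ over some extension~\cite[Proposition~88.8]{EKM}. Thus it comes from~$\Ch(Y)$ for~$i\ne2r-1,3r-1$.
\end{itemize}

Let~$\mathfrak a$ be the ideal generated by the~$e_i$ with~$i<3r$ and~$i\ne2r-1,3r-1$, and let~$\omega$ be their product. The ring~$\Ch(\bar Y)$ is a tensor product of truncated polynomial rings on the~$e_i$ with~$i$ odd, and~$e_{2r-1},e_{3r-1}$ have square zero. Hence~$\Ch(\bar Y)/\mathfrak a$ has basis~$1$,~$e_{2r-1}$,~$e_{3r-1}$,~$e_{2r-1}e_{3r-1}$, and
\begin{equation}\label{eqOmega}
\mathfrak a\,\omega=0,\qquad \deg(e_{2r-1}e_{3r-1}\omega)=1\in\mathbb F_2.
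\end{equation}

\subsection{Cobordism}

Let~$\Omega$ denote the algebraic cobordism of Levine--Morel~\cite{LM}. Its coefficient ring is the Lazard ring~$\LL=\bigoplus_d\LL_d$, graded by dimension, and~$\Omega/\LL_{>0}\Omega$ is the Chow ring. For a smooth variety~$X$ we put
\[
A(X)=\Omega(X)/(2,\LL_{\ge2})\Omega(X).
\]
The coefficient ring of~$A$ is~$\mathbb F_2[\beta]/(\beta^2)$, where~$\beta=[\PP^1]$. Its formal group law is~$x+y+\beta xy$, and~$A/\beta A=\Ch$. We use the Landweber--Novikov operation
\[
S=\sum_kS_kt^k:\Omega(X)\to\Omega(X)[t],\qquad [\varphi:Z\to X]\mapsto\varphi_*\bigl(c_t(\varphi^*T_X-T_Z)\bigr),
\]
where~$c_t$ is the Chern polynomial. It is a ring homomorphism and commutes with extension of the base field. Let~$\bfe_i\in\Omega^i(\bar Y)$ be the class of~$Z_i\to\bar Y$, with~$\bfe_i=0$ for~$i\ge3r$.

\begin{lemma}\label{lemOperation}
In~$A(\bar Y)$ we have
\[
S_k(\bfe_i)=\binom ik\bfe_{i+k}+\beta\binom i{k-1}\bfe_{i+k+1}+\beta\sum_{m=1}^k\binom{i-m}{k-m}\bfe_{m+1}\bfe_{i+k-m}.
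\]
\end{lemma}

\begin{proof}
Let~$\xi=c_1(\cO(1))$ and let~$l\in\Omega(Q)$ be the class of a maximal linear subspace. We use the same letters for their pull-backs to~$\PP(\Lambda)$, so that~$\bfe_i=\rho_*(l\xi^i)$.

We first compute~$c_m=c_m(\Lambda)$ in~$A(\bar Y)$, for~$m\ge1$. We know that~$c_m\in\beta A(\bar Y)$, so the formal group law gives
\begin{equation}\label{eqTwist}
c_t(\Lambda\otimes\cO(1))=\sum_{m\ge0}c_mt^m(1+t\xi)^{3r-m}.
\end{equation}
The top Chern class of~$\Lambda\otimes\cO(1)$ is zero, whence~$\xi^{3r-1+m}=\sum_{k\ge1}c_k\xi^{3r-1+m-k}$. Modulo~$\beta$, the class~$\rho_*(\xi^k)$ is~$1$ for~$k=3r-1$ and zero otherwise. Therefore~$\rho_*(\xi^{3r-1+m})=c_m$.

In codimension greater than~$3r-1$, every element of~$\Omega(Q)$ is an~$\LL$-linear combination of the~$l\xi^k$, so it is determined by its push-forward to the ambient projective space. The class of~$Q$ in that space is the formal double~$[2](\xi)$. Comparing push-forwards, we find
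\[
\xi^{3r-1+m}=\frac{[2](\xi)}{\xi}\,l\xi^m\qquad\text{in }\Omega(Q).
\]
In~$A$ we have~$[2](\xi)=\beta\xi^2$, and we conclude that~$c_m=\beta\bfe_{m+1}$.

The normal bundle of~$Z_i$ in~$\PP(\Lambda)$ has class~$(3r+i)\cO(1)-\cO(2)$, and the relative tangent bundle of~$\rho$ has class~$\Lambda\otimes\cO(1)-\cO$. Using~\eqref{eqTwist}, we obtain
\[
S(\bfe_i)=\rho_*\Bigl(l\xi^i(1+t\xi)^i\Bigl(1+\beta t\xi^2+\beta\sum_{m\ge1}\bfe_{m+1}t^m(1+t\xi)^{-m}\Bigr)\Bigr),
\]
and the lemma follows on expanding.
\end{proof}

The classes~$\bfe_i$ need not be defined over~$F$, even when the~$e_i$ are. The next lemma controls the difference between two lifts of a Chow class. We write~$s_d(\lambda)$ for the Milnor number of~$\lambda\in\LL_d$, the degree of the sum of the~$d$th powers of the tangential Chern roots.

\begin{lemma}\label{lemCoefficients}
\begin{enumerate}
\item For~$\lambda\in\LL_d$ with~$d>0$, the image of~$S(\lambda)$ in the theory~$A$ is~$\epsilon(\lambda)\beta t^{d-1}$, for some~$\epsilon(\lambda)\in\mathbb F_2$. On~$\LL_{2r+1}$, the map~$\epsilon$ is a multiple of~$s_{2r+1}$ modulo~$2$.
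\item The operation~$S$ induces an operation on~$\Ch(\bar Y)$, whose components preserve~$\mathfrak a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For reasons of dimension, only the coefficients of~$t^d$ and~$t^{d-1}$ can be non-zero in~$A$. The first is~$\deg c_d(-T)$, which is even for every smooth projective variety of dimension~$d>0$ (see~\cite{Me}). Since~$S$ is multiplicative and~$\beta^2=0$, the map~$\epsilon$ vanishes on decomposable elements. Finally,~$2r+2$ is not a prime power, so~$s_{2r+1}$ identifies the indecomposable quotient of~$\LL_{2r+1}$ with~$\mathbb Z$.

(ii) By~(i), the operation descends to~$\Ch(\bar Y)$, where~$S_k(e_i)=\binom ike_{i+k}$. Suppose that~$k>0$, that~$\binom ik$ is odd, and that~$i+k$ is~$2r-1$ or~$3r-1$. The lowest non-zero binary digit of~$k$ occurs in~$i$, so it does not occur in~$i+k$. Hence~$r$ divides~$k$ and~$i\equiv-1\pmod r$. As~$r\le k\le i<3r-1$, we get~$i=2r-1$. Thus the generators of~$\mathfrak a$ are mapped into~$\mathfrak a$.
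\end{proof}

\begin{proof}[Proof of Proposition~\ref{propCurve}]
Since~$r\ge4$, the class~$e_{3r-3}$ comes from~$Y$, as does~$\omega$. Choose homogeneous classes~$\mathbf z,\mathbf w\in\Omega(Y)$ whose images in~$\Ch(\bar Y)$ are~$e_{3r-3}$ and~$\omega$. Then~$S_{2r}(\mathbf z)\mathbf w\in\Omega(Y)$ has dimension one. We claim that its push-forward to~$\LL_1$ is an odd multiple of~$[\PP^1]$.

In~$\Omega(\bar Y)$ we can write
\[
\mathbf z=\bfe_{3r-3}+2y+\sum_\alpha\lambda_\alpha x_\alpha,\qquad \lambda_\alpha\in\LL_{d_\alpha},\quad d_\alpha>0,\quad x_\alpha\in\Omega^{3r-3+d_\alpha}(\bar Y).
\]
By Lemma~\ref{lemOperation}, in~$A(\bar Y)$ we have
\[
S_{2r}(\bfe_{3r-3})=\beta\Bigl(\bfe_{2r+1}\bfe_{3r-3}+(r-2)\bfe_{2r}\bfe_{3r-2}+\binom{r-1}2\bfe_{2r-1}\bfe_{3r-1}\Bigr).
\]
The first two products have image in~$\mathfrak a$, and~$\binom{r-1}2$ is odd because~$4$ divides~$r$. By~\eqref{eqOmega} and Lemma~\ref{lemCoefficients}(i), the multiple we are computing is congruent modulo~$2$ to
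\[
1+\sum_\alpha\epsilon(\lambda_\alpha)\deg\bigl(S_{2r+1-d_\alpha}(x_\alpha)\,\omega\bigr).
\]
Modulo~$\mathfrak a$, the image of~$x_\alpha$ in~$\Ch(\bar Y)$ is~$0$,~$e_{3r-1}$ or~$e_{2r-1}e_{3r-1}$, and~$S(e_{3r-1})=e_{3r-1}$. By Lemma~\ref{lemCoefficients}(ii), only the terms with~$d_\alpha=2r+1$ can contribute. In view of Lemma~\ref{lemCoefficients}(i), it remains to prove that
\begin{equation}\label{eqMilnor}
\sum_{d_\alpha=2r+1}s_{2r+1}(\lambda_\alpha)\deg(x_\alpha\omega)\equiv0\pmod 2.
\end{equation}

Let~$\Psi$ be the Landweber--Novikov operation defined like~$S$, but with~$c_t$ replaced by the sum of the~$(2r+1)$st powers of the Chern roots. This characteristic class is additive, so~$\Psi$ is a derivation. The Chern classes of~$\Lambda$ vanish in~$\Ch(\bar Y)$, so the image of~$\Psi(\bfe_{3r-3})$ there is a multiple of~$e_{5r-2}=0$. Hence the left side of~\eqref{eqMilnor} is, modulo~$2$, the degree of~$\Psi(\mathbf z)\mathbf w$. This is the degree of a zero-cycle on~$Y$, so it is even, and the claim is proved.

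The part of~$\Omega(Y)$ of dimension one is generated by morphisms~$Z\to Y$ from smooth connected projective curves, and the class of such a curve in~$\LL_1$ is~$\chi(Z,\cO_Z)[\PP^1]$. One of these curves therefore has odd Euler characteristic.
\end{proof}

\section{Existence of slots}

We now deduce from Proposition~\ref{propCurve} that slots exist in odd degree.

\begin{proposition}\label{propOdd}
Suppose that~$F$ has characteristic zero and that~$q$ is divisible by~$\pi_K$. Then~$q$ has a slot relative to~$K$ over some extension of odd degree.
\end{proposition}

The proof uses the symmetric square of the curve, as in Rost's construction of his degree formula, and the following theorem of Karpenko--Merkurjev.

\begin{theorem}[{\cite[Theorem~3.1]{KM}}]\label{thmKM}
Let~$\gamma$ be an anisotropic form of dimension at least three, and let~$W$ be a complete variety all of whose closed points have even degree. If~$W$ has a closed point of odd degree over~$F(\gamma)$, then~$\dim W\ge\dim\gamma-i_W(\gamma_{F(\gamma)})-1$.
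\end{theorem}

For~$\gamma=q$ the bound is~$5r-1$. By passing to a component, we may apply the theorem to reducible~$W$.

\begin{proof}[Proof of Proposition~\ref{propOdd}]
Passing to the fixed field of a Sylow~$2$-subgroup of the absolute Galois group, we may assume that every finite extension of~$F$ has~$2$-power degree; we then have to find a slot over~$F$. Let~$Z$ be as in Proposition~\ref{propCurve}. The degree of its field of constants divides~$\chi(Z,\cO_Z)$, so~$Z$ is geometrically connected, of even genus~$g$. All its closed points have even degree. As its canonical divisor has degree~$2g-2\equiv2\pmod4$, it has a point of degree two. This proves the proposition for~$K=F$, and from now on~$K=F(\sqrt s)$.

\textbf{Step 1:} We construct a smooth connected projective curve~$C$, a line bundle~$\cM$ of odd degree on~$C$ and a non-zero section~$f$ of~$\cM^2$ such that:
\begin{itemize}
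\item[(a)] the form~$q$ is hyperbolic over~$F(C)(\sqrt f)$;
\item[(b)] the generic fibre of~$h_f$ is isotropic;
\item[(c)] all zeros of~$f$ have even degree.
\end{itemize}

Let~$T$ be the symmetric square of~$Z$. The double cover~$Z\times Z\to T$ is obtained by taking the square root of a section~$f$ of~$\cM^2$, for a line bundle~$\cM$ on~$T$. The zero divisor of~$f$ is the image of the diagonal~$\Delta$, and is isomorphic to~$Z$. The pull-back of~$\cM$ is~$\cO(\Delta)$, so~$\cM\cdot\cM=\frac12\Delta\cdot\Delta=1-g$ is odd. In particular~$T$ has a rational point, and~$q$ is anisotropic over~$F(T)$.

Fix a non-zero~$v_0\in V$. The form~$q$ is hyperbolic over~$F(Z\times Z)$, so we can apply Lemma~\ref{lemSlots}(iii) relative to~$F$, that is, to the bilinear form~$\re h$. We get a rational section~$v$ of~$V\otimes_F\cM$ and a rational section~$c$ of~$\cM$ with
\[
q(v)=-fq(v_0),\qquad h(v,v_0)=c\sqrt s.
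\]
Since~$\cM\cdot\cM$ is odd, there is a prime divisor~$D$ on~$T$ with~$\cM\cdot D$ odd; if~$c\ne0$, we can and do choose it in the support of~$\operatorname{div}(c)$. Let~$C$ be the normalization of~$D$. It has a divisor of odd degree, hence a rational point, so~$q$ is anisotropic over~$F(C)$. It follows that~$D$ is not the zero divisor of~$f$, and that~$v$ has no pole along~$D$. Then~$c$ has no pole along~$D$ either, and so it vanishes there.

We pull back~$\cM$ and~$f$ to~$C$. The vector~$v+v_0j$ gives~(b). Both~(a) and~(c) hold because~$Z$ has a point over~$F(C)(\sqrt f)$ and over the residue field of each zero of~$f$.

\textbf{Step 2:} We define a variety whose rational points give slots. By~(b), Corollary~\ref{corFibres} provides a bundle~$\cE$ on~$C$, whose generic fibre has dimension~$2r$ over the quaternion division algebra~$B_{F(C)}(f)$. Choose a subspace of dimension~$r+1$ over this algebra, and let~$\cE_0\subset\cE$ be its saturation.

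Let~$U\subset C$ be the open set where~$f\ne0$. Over~$U$, the sheaf~$\cB$ is an Azumaya algebra of degree two. Thus the~$\cB$-stable subbundles of~$\cE_0$ of rank four are parametrized over~$U$ by a twisted form of the Grassmannian of planes in a space of dimension~$2r+2$. Let~$W_0$ be its closed subset of totally isotropic subbundles, and let~$W$ be the closure of~$W_0$ in the Grassmann bundle of rank four subbundles of~$\cE_0$ over~$C$. Then~$W$ is complete and
\[
\dim W\le4r+1<5r-1.
\]
By~(c), a rational point of~$W$ lies over a point~$z$ of~$U$, and then~$f(z)$ is a slot by Corollary~\ref{corFibres}(ii). By Theorem~\ref{thmKM}, it is therefore enough to find a point of~$W$ of odd degree over~$E=F(q)$.

\textbf{Step 3:} We find such a point. The anisotropic part of~$q_E$ is similar to a Pfister form~$\sigma$ divisible by~$\pf s$, say~$\sigma=\pf s\perp\sigma_1$. The form~$\sigma$ is anisotropic over~$E(C)$ and, by~(a), hyperbolic over~$E(C)(\sqrt f)$. Hence its pure subform represents~$-f$:
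\[
-f=-sb^2+\sigma_1(w),
\]
where~$b$ and the coordinates of~$w$ are rational sections of~$\cM$ on~$C_E$. As~$\deg\cM$ is odd, there is a closed point~$z$ of~$C_E$ of odd degree, which we choose in the support of~$\operatorname{div}(b)$ if~$b\ne0$. The extension~$E|F$ is regular, so~$f(z)\ne0$ by~(c). Since~$\sigma$ is anisotropic over~$E(z)$, neither~$b$ nor~$w$ has a pole at~$z$, and so~$b(z)=0$.

Thus~$\sigma_1$ represents~$-f(z)$ over~$E(z)$, and~$\sigma_{E(z)}$ contains~$\pf{s,f(z)}$. Consequently~$\cB(z)$ is a division algebra and~$f(z)$ is a slot of~$q$ over~$E(z)$. By Corollary~\ref{corFibres}(i), the space~$\cE(z)$ has a Lagrangian, of dimension~$r$ over~$\cB(z)$. It meets~$\cE_0(z)$ non-trivially, which gives an~$E(z)$-point of~$W$.
\end{proof}

We can now prove our first main result, in any characteristic different from two.

\begin{theorem}\label{thmDivisor}
For~$n\ge4$, every anisotropic form~$q$ of dimension~$2^n+2^{n-1}$ in~$I^n(F)$ is divisible by a~$2$-fold Pfister form over~$F$.
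\end{theorem}

\begin{proof}
Suppose first that~$F$ has characteristic zero. Proposition~\ref{propOdd} and Theorem~\ref{thmDescent}, with~$K=F$, show that~$q$ is divisible by~$\pf s$ for some~$s\in F^\times$. Applied again with~$K=F(\sqrt s)$, they show that~$q$ is divisible by~$\pf{s,\theta}$ for some~$\theta\in F^\times$.

In positive characteristic, let~$F_0$ be a complete discretely valued field of characteristic zero with residue field~$F$. Lifting diagonal entries to units defines a ring homomorphism~$W(F)\to W(F_0)$. So~$q$ lifts to an anisotropic form~$q_0$ in~$I^n(F_0)$, all of whose non-zero values have even valuation. Write~$q_0\cong\pf{s,\theta}\otimes\psi$. The diagonal entries of~$\psi$ are values of~$q_0$, and~$-s$ and~$-\theta$ are quotients of values. Thus all of them may be taken to be units, and we can reduce the isometry to~$F$.
\end{proof}

\section{Multiples of a quaternion norm form}

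In this section we fix Pfister forms~$\pi=\pf{s,\theta}$ and~$\tau=\pi\otimes\pf a$ over~$F$. We prove:

\begin{theorem}\label{thmSubform}
Let~$\gamma$ be an anisotropic multiple of~$\pi$ which is isotropic over~$F(\tau)$. Then~$\gamma$ contains~$y\tau$, for some~$y\in F^\times$.
\end{theorem}

The hypotheses imply that~$\pi$ and~$\tau$ are anisotropic. The quadric of the neighbour~$\pi\perp\qf{-a}$ of~$\tau$ is swept out by a pencil of quadric surfaces. We first treat a single surface, and then remove the dependence on the parameter of the pencil. Both steps use the global sections of a sublagrangian reduction, in the manner of Harder's theorem on forms over the affine line and of~\cite{MT}.

\begin{lemma}\label{lemSurface}
Let~$E|F$ be a field extension and let~$b\in E^\times$ be such that~$-s\theta b$ is not a square. Put~$\eta=\qf{1,-s,-\theta,-b}$, and let~$\gamma$ be an anisotropic multiple of~$\pi$ over~$E$ which is isotropic over~$E(\eta)$. Then in~$W(E)$ we have
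\[
\gamma=\gamma'+\sum_iy_i\,\pi\otimes\pf{b+s\theta c_i^2},\qquad y_i\in E^\times,\ c_i\in E,
\]
where~$\gamma'$ is a multiple of~$\pi$ with~$\dim\gamma'<\dim\gamma$.
\end{lemma}

\begin{proof}
We apply Section~\ref{secSlots} over~$E$, with~$K=E(\sqrt s)$, on the projective line with~$\cM=\cO(1)$ and~$f=\theta u^2+b$. Then~$E(u)_f=E(\eta)$. By Lemma~\ref{lemSlots}, a maximal totally isotropic submodule~$N$ of the generic fibre is non-zero. The resulting bundle~$\cE$ has anisotropic generic fibre, and~$\rk\cE<2\dim\gamma$.

By Lemma~\ref{lemBundle} and Riemann--Roch, the~$K$-space~$V'=H^0(\cE)$ has dimension at least~$\frac12\rk\cE$ over~$E$. The form~$h_f$ restricts to an anisotropic hermitian form~$h'$ on~$V'$, with values in~$H^0(\cB)=K$. The natural map
\[
V'\otimes_KB_{E(u)}(f)\to N^\perp/N
\]
preserves the forms, so it is injective, and by dimension it is bijective. Put~$\gamma'(v)=h'(v,v)$. Then~$\gamma'$ is anisotropic and~$\dim\gamma'<\dim\gamma$. By Lemma~\ref{lemSlots}(i), the form~$\gamma\perp-\gamma'$ is hyperbolic over~$E(\eta)$.

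Now let~$\delta$ be any non-zero anisotropic form which is hyperbolic over~$E(\eta)$. Since~$\eta$ is isotropic over~$E(\pi)$, the form~$\delta$ is hyperbolic over~$E(\pi)$. Thus, for a non-zero value~$y$ of~$\delta$, we have~$\delta\cong y(\pi\perp\delta_1)$ with~$\delta_1$ divisible by~$\pi$. The subform theorem gives~$y\eta\subset\delta$, so~$\qf{s\theta}\perp\delta_1$ represents~$-b$. Hence~$\delta_1$ represents~$-(b+s\theta c^2)$ for some~$c\in E$, and this element is non-zero by our hypothesis on~$b$. Therefore~$\delta$ contains~$y\pi\otimes\pf{b+s\theta c^2}$. The Pfister form here contains~$\eta$, so the complement is again hyperbolic over~$E(\eta)$.

By induction,~$\gamma-\gamma'$ is a sum of the required shape. In particular the class of~$\gamma'$ lies in~$\pi W(E)$, so~$\gamma'$ is a multiple of~$\pi$.
\end{proof}

\begin{lemma}\label{lemConstant}
Under the hypotheses of Theorem~\ref{thmSubform}, there is an anisotropic multiple~$\gamma'$ of~$\pi$ over~$F$ with~$\dim\gamma'<\dim\gamma$ and~$\gamma-\gamma'\in\tau W(F)$.
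\end{lemma}

\begin{proof}
Write~$\gamma=\pi\otimes\psi$ and put~$a_0=a/(s\theta)$. Let~$E=F(c)$ be a rational function field and put~$b=a-s\theta c^2$. Then~$-s\theta b=(s\theta)^2(c^2-a_0)$ is not a square, and~$E(\eta)$ is the function field of~$\pi\perp\qf{-a}$. So Lemma~\ref{lemSurface} applies to~$\gamma_E$.

The quadratic extension~$E(\sqrt{c^2-a_0})$ is the rational function field~$F(\zeta)$, where~$\zeta=c+\sqrt{c^2-a_0}$. Its non-trivial automorphism over~$E$ is~$\iota:\zeta\mapsto a_0/\zeta$. We have~$b+s\theta c_i^2=s\theta n_i$, where~$n_i=c_i^2-(c^2-a_0)$ is a norm from~$F(\zeta)$. Since~$s\theta\pi\cong\pi$, we obtain a form~$\psi'$ over~$E$, with~$\dim\psi'<\dim\psi$, such that
\begin{equation}\label{eqNorms}
\pi\otimes\Bigl(\psi-\psi'-\sum_iy_i\pf{n_i}\Bigr)=0\qquad\text{in }W(E).
\end{equation}

Let~$H$ be the quaternion algebra~$(s,\theta)_F$. We equip the division algebra~$D=H\otimes_FF(\zeta)$ with the tensor product of the canonical involution and~$\iota$. For a diagonal form~$\varphi$ over~$E$, let~$\varphi_D$ be the hermitian form over~$D$ with the same entries. By Jacobson's theorem, a hermitian form over~$H_E$ is hyperbolic if its associated quadratic form is. Moreover, the forms~$\pf{n_i}_D$ are hyperbolic. Thus~\eqref{eqNorms} shows that~$\psi_D$ is Witt equivalent to~$\psi'_D$, and so it is isotropic.

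Regard the space of~$\psi_D$ as the generic fibre of the trivial bundle~$H^{\dim\psi}\otimes\cO$ on the projective line with coordinate~$\zeta$. Let~$N$ be a maximal totally isotropic subspace, and let~$\cG$ be the quotient of the saturation of~$N^\perp$ by that of~$N$. Composing the form with the reduced trace gives a perfect pairing~$\iota^*\cG\times\cG\to\cO$. Hence~$\deg\cG=0$ and~$\dim_FH^0(\cG)\ge\rk\cG$. The form restricts to an anisotropic hermitian form on~$H^0(\cG)$ with values in~$H$. As in the previous proof, the map~$H^0(\cG)\otimes_HD\to N^\perp/N$ is then a bijective isometry. Diagonalizing, we get a form~$\varphi$ over~$F$ such that~$\gamma'=\pi\otimes\varphi$ is anisotropic,~$\dim\varphi<\dim\psi$, and~$(\psi\perp-\varphi)_D$ is hyperbolic.

Finally, let~$F'$ be the function field of the affine quadric of elements of~$H$ of reduced norm~$a_0$, and let~$x\in H_{F'}$ be its generic point. The reduced trace of~$x$ is transcendental over~$F$, so~$\zeta\mapsto x$ embeds~$F(\zeta)$ in~$H_{F'}$, carrying~$\iota$ to the canonical involution. Let~$H$ act on~$H_{F'}$ by left multiplication and~$F(\zeta)$ by right multiplication. This makes~$H_{F'}$ a left~$D$-module, and the involution of~$D$ acts as the adjoint for the norm form~$\pi_{F'}$. Tensoring over~$D$ with this module takes~$(\psi\perp-\varphi)_D$ to~$(\gamma\perp-\gamma')_{F'}$, and takes a Lagrangian to a Lagrangian. So~$\gamma\perp-\gamma'$ is hyperbolic over~$F'$. Since~$F'$ is the function field of the neighbour~$\pi\perp\qf{-a_0}$ of~$\tau$, the lemma follows.
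\end{proof}

To pass from this congruence to a subform we need one more lemma.

\begin{lemma}\label{lemEnvelope}
Let~$\delta$ be an anisotropic multiple of~$\tau$ containing~$\pi\otimes\qf{x_1,\dots,x_k}$. Then~$\delta\cong\delta_1\perp\delta_2$, where~$\delta_1$ and~$\delta_2$ are multiples of~$\tau$, and~$\delta_1$ contains~$\pi\otimes\qf{x_1,\dots,x_k}$ and has dimension at most~$8k$.
\end{lemma}

\begin{proof}
We use induction on~$k$, the case~$k=0$ being trivial. Take a decomposition for~$x_1,\dots,x_{k-1}$ and write~$\delta_1\cong(\pi\otimes\qf{x_1,\dots,x_{k-1}})\perp\delta_0$. By cancellation,~$x_k=x'+x''$, where~$x'$ and~$x''$ are values, possibly zero, of~$\delta_0$ and~$\delta_2$. If~$x''\ne0$, we move a summand~$x''\tau$ from~$\delta_2$ to~$\delta_0$. Then~$\delta_0$ is an anisotropic multiple of~$\pi$ which represents~$x_k$, so it contains~$x_k\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmSubform}]
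Let~$\gamma'$ be as in Lemma~\ref{lemConstant}. If~$\gamma$ and~$\gamma'$ have a common non-zero value~$y$, we can remove a summand~$y\pi$ from each. We may therefore assume that~$\delta=\gamma\perp-\gamma'$ is anisotropic, and hence a multiple of~$\tau$. Apply Lemma~\ref{lemEnvelope} to its subform~$-\gamma'$. Then~$\dim\delta_1\le2\dim\gamma'<\dim\delta$, so~$\delta_2$ is a non-zero multiple of~$\tau$. By cancellation it is a subform of~$\gamma$.
\end{proof}

\section{Forms of dimension~$24$ and~$48$}

In this final section we combine the previous results with the following criterion, which is a consequence of Theorem~\ref{thmGap} and the linkage theory of Elman--Lam.

\begin{proposition}[{\cite[Proposition~4.1]{Ho} for~$n=4$;~\cite[Proposition~2.5]{Lo}}]\label{propCriterion}
If~$q$ has a subform similar to an~$(n-1)$-fold Pfister form, then~$q$ is the tensor product of an~$(n-2)$-fold Pfister form and an Albert form.
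\end{proposition}

\begin{theorem}\label{thmMain}
Let~$F$ be a field of characteristic different from two and let~$n\in\{4,5\}$. Every anisotropic form~$q$ of dimension~$2^n+2^{n-1}$ in~$I^n(F)$ is the tensor product of an~$(n-2)$-fold Pfister form and an Albert form over~$F$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thmDivisor}, the form~$q$ is divisible by a~$2$-fold Pfister form~$\pi$. After scaling, we can write~$q\cong\tau\perp\gamma$, where~$\tau=\pi\otimes\pf a$ and~$\gamma$ is a multiple of~$\pi$. If~$n=4$, Proposition~\ref{propCriterion} applies to the subform~$\tau$.

Suppose that~$n=5$, so that~$\dim\gamma=40$. Over~$F(\tau)$ the form~$q$ is isotropic, so its anisotropic part has dimension at most~$32$, by Theorem~\ref{thmGap}. It is Witt equivalent to~$\gamma$ over this field, and hence~$\gamma_{F(\tau)}$ is isotropic. By Theorem~\ref{thmSubform}, the form~$\gamma$ contains~$y\tau$ for some~$y\in F^\times$. Thus~$q$ contains the~$4$-fold Pfister form~$\tau\otimes\qf{1,y}$, and Proposition~\ref{propCriterion} applies again.
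\end{proof}

\end{document}
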